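\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rmk}[lemma]{Remark}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\CCC}{\mathbb{C}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{\bf Natural boundaries of the Lindstedt series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lindstedt series of a KAM curve of the standard map converges when the perturbation parameter is small. The numerical work of Greene and Percival, and of Berretti and Chierchia, led to the conjecture that its sum has a natural boundary both in the angle and in the perturbation parameter. We prove the existence of both boundaries, for every standard-like map whose force is a trigonometric polynomial and every rotation number for which the series converges. For all angles outside a set of zero capacity the series has the same Riemann surface, and this surface lies over a bounded disc. For Diophantine rotation numbers, every singularity away from the origin is either an algebraic branch point or a point where the analyticity strip of the curve collapses, and all but countably many rays end at a point of the second kind. We also show that the sum can be multivalued, so that the conjecture has to be read on the Riemann surface. The proofs work in configuration space and rest on a converse KAM theorem for complex parameters. The natural boundary in the parameter is also obtained for some maps in higher dimension, including the Froeschl\'e map.
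\end{abstract}

\section{Introduction}\label{sec:1}

Consider the area-preserving map of the cylinder
\begin{equation}\label{eq:1.1}
(x,y)\mapsto \bigl(x+y+\e F(x),\,y+\e F(x)\bigr),
\end{equation}
where $F$ is a real trigonometric polynomial with zero average. The choice $F(x)=\sin x$ gives the standard map. In configuration space the orbits solve $x_{n+1}-2x_n+x_{n-1}=\e F(x_n)$. An invariant curve with rotation number $\om$ carries orbits of the form $x_n=\theta+n\om+u(\theta+n\om,\e)$, where $u$ is periodic in $\theta$ and
\begin{equation}\label{eq:1.2}
u(\theta+\om,\e)-2u(\theta,\e)+u(\theta-\om,\e)=\e F(\theta+u(\theta,\e)).
\end{equation}
The expansion of $u$ in powers of $\e$ is the \emph{Lindstedt series}.

The behaviour of such series for small $\e$ is well understood. Their convergence follows from KAM theory \cite{M}, and can be traced to cancellations among the terms of each order \cite{E,Ga}. Corsi, Gentile and Procesi \cite{CGP} found the cancellations for oscillators in Cartesian coordinates, with Moser's modifying terms, and obtained solutions holomorphic in a region of the form $|\e|e^{C|\im t|}\le{\rm const}$. For (\ref{eq:1.2}) the Bryuno condition on $\om$ is sufficient \cite{BG2,G}, and for the standard map the radius of convergence is known up to a bounded factor \cite{D,BG2}. These results provide a region where the sum is holomorphic. They do not say how far the sum can be continued, or what stops it.

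An answer has long been expected on numerical grounds. Greene and Percival \cite{GP} found that, as a function of $\theta$, the solution is holomorphic in a strip whose edges appear to be natural boundaries. Using Pad\'e approximants, Berretti and Chierchia \cite{BC} found that the golden curve of the standard map appears to have a natural boundary in the complex $\e$-plane too. The same was observed for other forces and rotation numbers \cite{BCCF,FL,BFG}, together with the collapse of the strip at the breakdown of the curve; see \cite{BCL} for recent computations in dimensions two and four. De la Llave and Tompaidis \cite{LT} proposed that the boundary is formed by accumulating branch points. To our knowledge the natural boundary in $\e$ has not been proved for any real force and any rotation number.

For the semistandard map, $F(x)=e^{ix}$, the solution depends only on $\e e^{i\theta}$, and the two questions coincide. For a real force there is no such reduction. Converse KAM theory \cite{Ma,MP} shows that no real invariant curve exists for large real $\e$. However, it relies on the ordering of the real line, and it does not prevent the series from being continued around the real singularities, into a region where it describes complex invariant curves.

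In this paper we prove that both natural boundaries exist. The first ingredient is a converse KAM theorem for complex $\e$. We look at the shortest interval on which $\theta+u$ moves by $\pi$. On this interval the left hand side of (\ref{eq:1.2}) varies by at most $4\pi$, while the right hand side varies by an amount at least proportional to $|\e|$, wherever the curve lies in the complex cylinder. This is the expansion familiar from the anti-integrable limit \cite{AA}, applied to the modulus of continuity of the curve. The second ingredient is rigidity. If $u$ crosses the edge of its strip at a single point, then it crosses the whole edge. With some potential theory, this implies that the series at a typical fixed angle can be continued only as long as the whole invariant curve can. Finally, an a priori bound and a modifying terms theorem allow us to classify the singularities.

We do not prove that the boundary in $\e$ is a Jordan curve, or that the function is single-valued for the golden mean. In fact single-valuedness fails for some noble rotation numbers. Our method is specific to discrete time and does not cover the flows of \cite{CGP}; their discrete analogue is discussed in Appendix \ref{app:b}.

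\section{Statement of the results}\label{sec:2}

Set $\TTT=\RRR/2\pi\ZZZ$, and denote by $\av{\cdot}$ the average over $\TTT$. Let $S_w=\{\theta\in\CCC/2\pi\ZZZ:|\im\theta|<w\}$, and let $\|\cdot\|_w$ be the supremum norm on $S_w$. Throughout, $\om/2\pi$ is irrational and
\[
F(x)=\sum_{0<|k|\le m}F_ke^{ikx},\qquad F_{-k}=\overline{F_k},\qquad F_m\neq0 .
\]
Write $v^\pm(\theta)=v(\theta\pm\om)$ and $\Delta v=v^+-2v+v^-$. By a \emph{solution at} $\e\in\CCC$ we mean a periodic function $u$, holomorphic near $\TTT$, such that
\begin{equation}\label{eq:2.1}
\Delta u=\e F(\theta+u),\qquad \av{u}=0 .
\end{equation}
We always set $x(\theta)=\theta+u(\theta)$. The largest strip to which $u$ extends holomorphically is written as $-\s_-<\im\theta<\s_+$, and $\s(u)=\min\{\s_+,\s_-\}$.

A \emph{family at} $\e_0$ is a germ along $\TTT\times\{\e_0\}$ of a holomorphic function $u(\theta,\e)$ such that $u(\cdot,\e)$ is a solution at $\e$. Equation (\ref{eq:2.1}) has a unique formal solution in powers of $\e$. We say that the Lindstedt series \emph{converges} if this formal solution defines a family at $0$. This is the case for all Bryuno rotation numbers \cite{BG2,G}, and in particular when $\om$ is Diophantine, that is, when
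\begin{equation}\label{eq:2.2}
|e^{ik\om}-1|\ge\gamma|k|^{-\tau}\qquad\forall k\in\ZZZ\setminus\{0\}
\end{equation}
for some $\gamma,\tau>0$.

Let $\Sigma$ be the set of families obtained from the Lindstedt series by analytic continuation in $\e$. It is a connected Riemann surface, and the map $p:\Sigma\to\CCC$ which sends a family to its base point is a local homeomorphism. By the Poincar\'e--Volterra theorem $\Sigma$ is separable. For $P\in\Sigma$ we denote by $u_P$ the corresponding solution at $p(P)$. Paths in the $\e$-plane start at $0$, and their lifts to $\Sigma$ start at the Lindstedt series.

\begin{theorem}\label{thm:1}
Assume that the Lindstedt series converges, and set $R=2\pi\,4^m/|F_m|$. Then $|p|\le R$ on $\Sigma$. Moreover there is a set $E\subset\TTT$ of zero logarithmic capacity such that, for $\theta\in\TTT\setminus E$, the power series $\e\mapsto u(\theta,\e)$ can be continued along a path if and only if the path lifts to $\Sigma$. In particular, it cannot be continued along any path which leaves the disc $|\e|\le R$.
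\end{theorem}

Thus $p(\Sigma)$ is a bounded domain, and no branch of the function can be continued beyond its boundary. The set $E$ has Hausdorff dimension zero. It cannot be omitted, since $u(0,\e)\equiv0$ when $F$ is odd. For the standard map $R=16\pi$, and we have not tried to optimise this value.

The result on the angle needs no arithmetic condition.

\begin{theorem}\label{thm:2}
Let $u$ be any solution at $\e\in\CCC\setminus\{0\}$. Then $\s_+$ and $\s_-$ are finite, and $u$ cannot be continued across any point of the lines $\im\theta=\s_+$ and $\im\theta=-\s_-$.
\end{theorem}

The next result says what the boundary in $\e$ is made of.

\begin{theorem}\label{thm:3}
Let $\om$ be Diophantine. Let $\e(t)$, $t\in[0,1]$, be a path ending at $\e_*\ne0$, with $\e(t)\neq\e_*$ for $t<1$. Assume that it has a lift $P_t$ on $[0,1)$, but not on $[0,1]$. Then one of the following holds.
\begin{itemize}
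\item[(a)] \emph{Branch point:} for some integer $\nu\ge2$, and $t$ close to $1$, the family $P_t$ is a determination of a holomorphic function of $\theta$ and $(\e-\e_*)^{1/\nu}$, defined near $\TTT\times\{0\}$.
\item[(b)] \emph{Breakdown:} $\s(u_{P_t})\to0$ as $t\to1$.
\end{itemize}
On every ray from the origin the continuation stops at a point with $|\e_*|\le R$. Case (b) occurs on all but countably many rays, and it occurs on the two real rays.
\end{theorem}

In particular the breakdown points surround the origin, and their set has positive one-dimensional Hausdorff measure. The passage to a Riemann surface cannot be avoided.

\begin{theorem}\label{thm:4}
Let $F(x)=\sin x$ and $\om=2\pi/(n+\phi)$, with $\phi=(\sqrt5-1)/2$. If the integer $n$ is large enough, then $p$ is not injective. Hence $\e\mapsto u(\theta,\e)$ is multivalued for all but finitely many $\theta\in\TTT$.
\end{theorem}

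The paper is arranged as follows. Section \ref{sec:3} collects some elementary estimates, and Section \ref{sec:4} contains the converse KAM theorem. Theorem \ref{thm:2} is proved in Section \ref{sec:5}, and is used in Section \ref{sec:6} to prove Theorem \ref{thm:1}. Sections \ref{sec:7} and \ref{sec:8} are devoted to Theorems \ref{thm:3} and \ref{thm:4}.

Since no ordering is used, part of the argument survives in higher dimension. Consider (\ref{eq:2.1}) with $\theta\in\TTT^d$, $u\in\CCC^d$ and $F=\nabla V$, where $V=\sum_kV_ke^{ik\cdot x}$ is a real trigonometric polynomial. We allow two classes of potentials.
\begin{itemize}
\item[(V1)] $V(x)=\sum_{j=1}^dW_j(k_j\cdot x)$, where $k_1,\dots,k_d\in\ZZZ^d$ are linearly independent and no $W_j$ is constant.
\item[(V2)] $d=2$, the convex hull of $\{k:V_k\ne0\}$ has non-empty interior, and for each of its edges $L$ the function $V_L=\sum_{k\in L}V_ke^{ik\cdot x}$ has no critical point in $\CCC^2$.
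\end{itemize}
The first class contains chains of coupled rotators of any length, pinned at one end. The second contains the Froeschl\'e potential $a_1\cos x_1+a_2\cos x_2+a_3\cos(x_1+x_2)$ with $a_1a_2a_3\ne0$, because each edge then carries exactly two modes, which are independent.

\begin{theorem}\label{thm:5}
Let $V$ satisfy (V1) or (V2). There is $R=R(V)$ with the following property. If the translation by $\om$ is minimal on $\TTT^d$ and the Lindstedt series converges, then for almost every $\theta\in\TTT^d$ the germ $\e\mapsto(u(\theta,\e),u(\theta+\om,\e))$ cannot be continued along any path which leaves the disc $|\e|\le R$.
\end{theorem}

The proof is given in Appendix \ref{app:a}.

\section{Preliminary results}\label{sec:3}

We shall use Chebyshev's inequality: the maximum modulus of a monic polynomial of degree $n$ on an interval of length $h$ is at least $2(h/4)^n$.

\begin{lemma}\label{lem:3.1}
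Let $0<h\le\pi$. Let $\Gamma\subset\CCC$ be a connected set which contains $x_0$ and a point at distance at least $h$ from $x_0$. Then
\[
\sup_{x\in\Gamma}|F(x)-F(x_0)|\ge2|F_m|\,(h/2\pi)^{2m}.
\]
\end{lemma}

\begin{proof}
The function $e^{imx}(F(x)-F(x_0))$ is a polynomial of degree $2m$ in $e^{ix}$, with leading coefficient $F_m$ and constant term $F_{-m}$. Its roots can be written as $e^{ia_1},\dots,e^{ia_{2m}}$, and $\sum_j\im a_j=0$ because $|F_{-m}|=|F_m|$. Therefore
\[
|F(x)-F(x_0)|=|F_m|\prod_{j=1}^{2m}2\Bigl|\sin\frac{x-a_j}2\Bigr|
\ge|F_m|\prod_{j=1}^{2m}\frac2\pi\dist(x,a_j+2\pi\ZZZ),
\]
where we used $|\sin z|^2=\sin^2(\re z)+\sinh^2(\im z)$.

Set $s_j=\dist(x_0,a_j+2\pi\ZZZ)$. For each $t\in[0,h]$ there is $x\in\Gamma$ with $|x-x_0|=t$. The point of $a_j+2\pi\ZZZ$ closest to $x_0$ is at distance at least $|t-s_j|$ from $x$. The other points are at distance at least $\max\{s_j,2\pi-s_j\}$ from $x_0$, and hence, as $t\le\pi$, also at distance at least $|t-s_j|$ from $x$. So $|F(x)-F(x_0)|\ge|F_m|(2/\pi)^{2m}\prod_j|t-s_j|$. Chebyshev's inequality concludes the proof.
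\end{proof}

Since $|F(x)|\ge\frac12|F_m|e^{m|\im x|}$ for large $|\im x|$, there is $C_0=C_0(F)$ such that
\begin{equation}\label{eq:3.1}
|\im x|\le C_0+|F(x)|^{1/2}\qquad\forall x\in\CCC .
\end{equation}

\begin{lemma}\label{lem:3.2}
(1) Assume (\ref{eq:2.2}) and let $0<\de<s\le1$. If $v$ is holomorphic on $S_s$ and $\av v=0$, then $z^+-z=v$ has a unique solution with $\av z=0$, and $\|z\|_{s-\de}\le C(\tau)\gamma^{-1}\de^{-\tau-1}\|v\|_s$.\\
(2) Let $\de_n=2^{-n}\de_0$, and let $e_n\ge0$ satisfy $e_{n+1}\le C\de_n^{-a}e_n^2$, with $a>0$. If $e_0$ is small enough, then $\sum_n\de_n^{-b}e_n=O(e_0)$ for every fixed $b$.
\end{lemma}

\begin{proof}
For (1), divide the Fourier coefficients by $e^{ik\om}-1$. For (2), note that the numbers $e_n'=2^aC\de_n^{-a}e_n$ satisfy $e'_{n+1}\le(e'_n)^2$.
\end{proof}

\section{Converse KAM theory for complex parameters}\label{sec:4}

\begin{lemma}\label{lem:4.1}
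If $\e\in\CCC$ and a continuous function $u:\TTT\to\CCC$ satisfies $\Delta u=\e F(\theta+u)$, then $|\e|\le R$.
\end{lemma}

\begin{proof}
The function $x=\theta+u$ is uniformly continuous on $\RRR$, and $x(\theta+2\pi)=x(\theta)+2\pi$. Hence
\[
\de=\min\{|\theta-\theta'|:\ |x(\theta)-x(\theta')|\ge\pi\}
\]
exists and is positive. Let it be attained on the interval $[\theta_0,\theta_0+\de]$. By continuity $|x(\theta)-x(\theta')|\le\pi$ whenever $|\theta-\theta'|\le\de$. This applies to the pairs $(\theta,\theta_0)$ and $(\theta\pm\om,\theta_0\pm\om)$, for every $\theta$ in the interval. As $\Delta x=\Delta u$, we get
\[
|\e|\,|F(x(\theta))-F(x(\theta_0))|=|\Delta x(\theta)-\Delta x(\theta_0)|\le4\pi .
\]
Lemma \ref{lem:3.1}, with $h=\pi$ and $\Gamma=x([\theta_0,\theta_0+\de])$, gives $2|F_m|4^{-m}|\e|\le4\pi$.
\end{proof}

\section{A priori bounds and the boundary in the angle}\label{sec:5}

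Write $|v|_s=\av{|v(\cdot+is)|^2}^{1/2}$. The next lemma shows that the size of a solution is controlled by the mere width of its strip.

\begin{lemma}\label{lem:5.1}
Given $\e_1,w>0$, there is $C=C(F,\e_1,w)$ such that the following holds. If $u$ is a solution at $\e$, with $|\e|\ge\e_1$, and if $s,s'\in(-\s_-,\s_+)$ satisfy $|s-s'|\ge w$, then
\[
|u|_s\le C(1+|s|+|s'|).
\]
In particular, the solutions with $|\e|\ge\e_1$ and $\s(u)\ge w$ are uniformly bounded on $S_{w/2}$.
\end{lemma}

\begin{proof}
Equation (\ref{eq:2.1}) holds in the whole strip, so that $|F(x)|_s\le4|u|_s/\e_1$. By (\ref{eq:3.1}),
\begin{equation}\label{eq:5.1}
|\im x|_s\le C_0+2(|u|_s/\e_1)^{1/2},\qquad|\im u|_s\le|s|+|\im x|_s .
\end{equation}

Conversely, $u$ is controlled by its imaginary part on two lines. Let $u_k$ be the Fourier coefficients of $u$. For $k\ne0$ set $\alpha=u_ke^{-ks}$, $\beta=\overline{u_{-k}}\,e^{ks}$ and $\rho=e^{-k(s'-s)}$. The $k$-th Fourier coefficients of $2i\im u$ on the lines $\im\theta=s$ and $\im\theta=s'$ are $A=\alpha-\beta$ and $A'=\rho\alpha-\rho^{-1}\beta$. Thus
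\[
|\alpha|=\frac{|A'-\rho^{-1}A|}{|\rho-\rho^{-1}|}\le\frac{|A|+|A'|}{1-e^{-2w}} .
\]
Since $u_0=0$, Parseval's identity gives $|u|_s\le2(1-e^{-2w})^{-1}(|\im u|_s+|\im u|_{s'})$. The same bound holds for $|u|_{s'}$. By (\ref{eq:5.1}), the finite number $Y=\max\{|u|_s,|u|_{s'}\}$ satisfies $Y\le C(1+|s|+|s'|+Y^{1/2})$, and the first assertion follows. For the second, take $s=-s'=\pm3w/4$ and sum the Fourier series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We consider the upper edge; the lower one is treated in the same way.

1. Suppose that $\s_+=\infty$. Lemma \ref{lem:5.1}, with $s'=0$, gives $|u|_s=O(s)$ as $s\to+\infty$. The average of $u$ on every horizontal line is zero, so the average of $\im x$ on the line $\im\theta=s$ equals $s$. Then (\ref{eq:5.1}) gives $s\le|\im x|_s=O(s^{1/2})$, which is absurd. Hence $\s_+<\infty$.

2. Let $G_n(a,b)$ be the $n$-th term of the solution of $x_{n+1}-2x_n+x_{n-1}=\e F(x_n)$ with $x_0=a$ and $x_1=b$. It is an entire function, and
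\begin{equation}\label{eq:5.2}
G_n(a,b+2\pi)=G_n(a,b)+2\pi n,\qquad x(\theta+n\om)=G_n(x(\theta),x^+(\theta)).
\end{equation}
Suppose that \emph{both} $x$ and $x^+$ extend to a small disc $D$ centred on the edge. By (\ref{eq:5.2}), $x$ extends to all the discs $D+n\om+2\pi\ZZZ$, $n\ge0$. These cover the edge. The extensions are compatible, because the intersection of two such discs is convex and, if not empty, meets the strip. So $u$ extends to a wider strip, which is impossible. This is the classical argument by irrational rotation.

3. Now suppose only that $x$ extends to a small disc centred on the edge. Let $D_1$ be the concentric disc of half the radius. Choose $n\ge1$ with $n\om$ so close to $2\pi\ZZZ$ that $x(\theta+n\om)$ also extends to $D_1$. The function
\[
\Phi(\theta,b)=G_n(x(\theta),b)-x(\theta+n\om)
\]
is holomorphic on $D_1\times\CCC$. By (\ref{eq:5.2}), $\Phi(\theta,\cdot)$ is non-constant for every $\theta$, and $\Phi(\theta,x^+(\theta))=0$ in the lower half of $D_1$.

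If $|x^+|$ tended to infinity at every point of the horizontal diameter of $D_1$, then $1/x^+$ would vanish identically, by the reflection principle. So $x^+$ has a finite cluster value $b_1$ at some point $\theta_1$ of the diameter. Choose a disc $B$ centred at $b_1$, and then a disc $D_2\subset D_1$ centred at $\theta_1$, such that $\Phi\ne0$ on $D_2\times\partial B$. On the lower half of $D_2$, which is connected, $x^+$ avoids $\partial B$ and takes some value in $B$. Hence it stays in $B$.

By the Weierstrass preparation theorem, the zeros of $\Phi(\theta,\cdot)$ in $B$ are the roots of a monic polynomial with coefficients holomorphic in $D_2$. Outside a discrete subset of $D_2$, the distinct roots are locally given by holomorphic functions. Choose a point of the diameter outside this subset. Near that point, and below the edge, $x^+$ coincides with one of these functions. So both $x$ and $x^+$ extend to a disc centred on the edge, in contradiction with item 2.
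\end{proof}

\section{Continuation in the perturbation parameter}\label{sec:6}

We need two classical facts; see \cite{R,K}. Let $v_k$ be subharmonic functions, locally uniformly bounded above. Let $v=\limsup v_k$, and let $v^*$ be its upper semicontinuous regularisation.
\begin{itemize}
\item (Brelot--Cartan) One has $v=v^*$ outside a set of zero capacity.
\item (Hartogs) If $v^*(\theta_*)<A$, then $v_k\le A$ on a fixed neighbourhood of $\theta_*$ for all large $k$.
\end{itemize}

For $P\in\Sigma$, let $r(P)$ be the radius of the largest disc centred at $p(P)$ which lifts to $\Sigma$ through $P$. It is finite by Lemma \ref{lem:4.1}. For $\theta\in\TTT$, let $r(\theta,P)$ be the radius of convergence of the Taylor series in $\e$ of the family $P$ at the angle $\theta$. Clearly $r(\theta,P)\ge r(P)$.

\begin{lemma}\label{lem:6.1}
For each $P\in\Sigma$ one has $r(\theta,P)=r(P)$ for all $\theta\in\TTT$ outside a set $E_P$ of zero capacity.
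\end{lemma}

\begin{proof}
Set $\e_0=p(P)$ and $r=r(P)$, and write the family as
\begin{equation}\label{eq:6.1}
u(\theta,\e)=\sum_{k\ge0}c_k(\theta)(\e-\e_0)^k .
\end{equation}
On some strip the functions $v_k=k^{-1}\log|c_k|$, $k\ge1$, are subharmonic and uniformly bounded above. On $\TTT$ one has $v(\theta)=-\log r(\theta,P)$. By the Brelot--Cartan theorem it is enough to prove that $v^*\ge-\log r$ on $\TTT$. Suppose that this fails at $\theta_*\in\TTT$.

1. By Hartogs' lemma there are $r_1>r$, a constant $M_1$ and a disc $D=\{|\theta-\theta_*|<\de\}$ such that
\begin{equation}\label{eq:6.2}
\sup_D|c_k|\le M_1r_1^{-k}\qquad\forall k\ge0 .
\end{equation}

2. Let $|\e-\e_0|<r$ and $\e\ne0$. For real $\theta$ the series (\ref{eq:6.1}) represents the solution $u(\cdot,\e)$. By (\ref{eq:6.2}) it extends this solution to $D$. Theorem \ref{thm:2} now forces $\s(u(\cdot,\e))\ge\de$, since otherwise $D$ would cross an edge of the strip.

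Take $r_2<r$ with $r_2\ne|\e_0|$. By Lemma \ref{lem:5.1} the solutions on the circle $|\e-\e_0|=r_2$ are uniformly bounded on $S_{\de/2}$. Cauchy's formula gives
\begin{equation}\label{eq:6.3}
\|c_k\|_{\de/2}\le M_2r_2^{-k}\qquad\forall k\ge0,
\end{equation}
with $M_2$ depending on $r_2$.

3. By the two-constants theorem there is $\beta\in(0,1)$, depending only on $\de$, such that every bounded holomorphic function $c$ on $S_{\de/2}$ satisfies
\[
\|c\|_{\de/4}\le\Bigl(\sup_{|\theta-\theta_*|\le\de/4}|c|\Bigr)^\beta\,\|c\|_{\de/2}^{1-\beta}.
\]
By (\ref{eq:6.2}) and (\ref{eq:6.3}), the series (\ref{eq:6.1}) converges on $S_{\de/4}$ for $|\e-\e_0|<r_1^\beta r_2^{1-\beta}$. Its sum solves (\ref{eq:2.1}) by the identity principle. For $r_2$ close to $r$ this radius exceeds $r$, which contradicts the definition of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The bound on $p$ is Lemma \ref{lem:4.1}. Let $E$ be the union of the sets $E_P$ over a countable dense subset of $\Sigma$. It has zero capacity. Fix $\theta\notin E$. Both $r(P)$ and $r(\theta,P)$ depend continuously on $P$, so they coincide on all of $\Sigma$.

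If a path lifts to $\Sigma$, then $u(\theta,\cdot)$ can be continued along it. Conversely, suppose that $u(\theta,\cdot)$ can be continued along a path. The radii of convergence of its germs along the path are bounded below by some $\rho>0$. As long as the lift $P_t$ exists, one has $r(P_t)=r(\theta,P_t)\ge\rho$. Hence the lift exists along the whole path.
\end{proof}

\section{Modifying terms and the nature of the singularities}\label{sec:7}

\subsection{Torsion}

On $\CCC^2/(2\pi,2\pi)\ZZZ$ consider the map $f_\e(a,b)=(b,\,2b-a+\e F(b))$, which has Jacobian $1$. A solution $u$ gives a curve $K=(x,x^+)$ with $f_\e\circ K=K^+$.

The curve $K$ is an injective immersion of its strip. Indeed, a zero of $K'$ would propagate along an orbit of the rotation and give $K'\equiv0$, whereas $\av{x'}=1$. Likewise, $K(\theta_1)=K(\theta_2)$ implies $K(\theta_1+t)=K(\theta_2+t)$ for all real $t$, and averaging gives $\theta_1=\theta_2$.

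The two components of $K'$ are holomorphic functions on an annulus without common zeros. So there is a periodic holomorphic vector $N$ with $\det(K',N)=1$. Since $f_\e$ preserves area,
\[
Df_\e(K)K'=(K')^+,\qquad Df_\e(K)N=N^++T\,(K')^+
\]
for some periodic function $T$. Define the \emph{torsion} of $u$ as $\calT(u)=\av T$. It does not depend on $N$, because replacing $N$ with $N+zK'$ adds $z-z^+$ to $T$.

\begin{lemma}\label{lem:7.1}
(1) If $\calT(u)\ne0$, every continuous periodic solution of $Df_\e(K)\eta=\eta^+$ is a constant multiple of $K'$.\\
(2) If $x'>0$ on $\TTT$, then $\calT(u)>0$.\\
(3) The function $P\mapsto\calT(u_P)$ is holomorphic on $\Sigma$, with isolated zeros.
\end{lemma}

\begin{proof}
Write $\eta=\xi_1K'+\xi_2N$. Then $\xi_2^+=\xi_2$ and $\xi_1^+=\xi_1+T\xi_2$. So $\xi_2$ is constant, $\calT(u)\xi_2=0$, and (1) follows. If $x'>0$ we can take $N=(0,1/x')$ near $\TTT$, and then $T=1/(x'(x')^+)$; this gives (2). Near a given $P$ we may use the vector $N$ of $u_P$, divided by $\det(K',N)$, so the torsion is holomorphic on $\Sigma$. It equals $1$ at the Lindstedt series, and (3) follows.
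\end{proof}

\subsection{Local description of the solutions}

For complex $\e$ the torsion may vanish, so we need a modifying terms theorem. The idea is Moser's \cite{M}, and the scheme is that of \cite{DGJV,GHL}. We give the proof because our maps and curves are not real.

\begin{lemma}\label{lem:7.2}
Let $\om$ be Diophantine, let $0<w\le1/5$, and let $u_*$ be a solution at $\e_*$, holomorphic on $S_{5w}$. There exist a polydisc $\calN\subset\CCC^2$ centred at $(\e_*,0)$ and holomorphic functions $\lambda:\calN\to\CCC^2$ and $U:S_w\times\calN\to\CCC$, with $\lambda(\e_*,0)=0$ and $U(\cdot,\e_*,0)=u_*$, such that the following holds.
\begin{itemize}
\item[(1)] If $\lambda(\e,c)=0$, then $U(\cdot,\e,c)$ is a solution at $\e$. If $\lambda\equiv0$, all these solutions have zero torsion.
\item[(2)] Fix $0<w'\le w$. If $u$ is a solution at $\e$ and $|\e-\e_*|+\|u-u_*\|_{w'}$ is small enough, then $u=U(\cdot,\e,c(u))$ and $\lambda(\e,c(u))=0$. Here $c(u)$ depends holomorphically on $u$, and $c(u_*)=0$.
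\end{itemize}
\end{lemma}

\begin{proof}
1. \emph{Coordinates.} Let $K_*$ and $N$ be associated with $u_*$. The map $(\varphi,\rho)\mapsto K_*(\varphi)+\rho N(\varphi)$ has Jacobian $1+\rho\det(N',N)$. Replace $\rho$ with $I=\rho+\frac12\rho^2\det(N',N)$. We obtain an area-preserving chart $\Psi(\varphi,I)$ on a neighbourhood of $\overline{S_{4w}}\times\{0\}$. For $\e$ close to $\e_*$, the map $g_\e=\Psi^{-1}\circ f_\e\circ\Psi$ is defined on a smaller neighbourhood of this set, and $g_{\e_*}(\varphi,0)=(\varphi+\om,0)$. We look for $H(\theta)=(\theta,0)+h(\theta)$, with $h$ periodic, and for $\lambda\in\CCC^2$, such that
\begin{equation}\label{eq:7.1}
Z:=g_\e\circ H-H^++\lambda=0,\qquad\av h=(0,c).
\end{equation}

2. \emph{The linear problem.} Let $h$ and $h'$ be small on $S_{s_0}$, with $2w\le s_0\le3w$. Set
\[
M=\begin{pmatrix}1+h_1'&0\\h_2'&(1+h_1')^{-1}\end{pmatrix},\qquad B=(M^+)^{-1},\qquad
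J=\begin{pmatrix}1&T\\0&1\end{pmatrix},
\]
where now $T$ is the upper right entry of $B\,Dg_\e(H)M$. Given a periodic function $G$, consider the system
\begin{equation}\label{eq:7.2}
J\xi-\xi^++B\mu=G,\qquad\av{M\xi}=0,
\end{equation}
for a periodic $\xi$ and a constant $\mu\in\CCC^2$.

Once $\mu$ and $\av\xi$ are given, the non-zero Fourier modes of the first equation determine $\xi_2$ and then $\xi_1$, by Lemma \ref{lem:3.2}. The average of the first equation, together with the second equation, is a $4\times4$ linear system for $(\mu,\av\xi)$. For $h=0$ it reads $\av\xi=0$, $\mu_2=\av{G_2}$, $\mu_1+\av{T\xi_2}=\av{G_1}$, and it is invertible. Its matrix depends continuously on $\e$ and on $h$ in the norm $\|\cdot\|_{2w}$, so it remains uniformly invertible for small $h$ and $\e-\e_*$. Thus (\ref{eq:7.2}) has a unique solution, and
\begin{equation}\label{eq:7.3}
\|\xi\|_{s-\de}+|\mu|\le C\de^{-a}\|G\|_s,\qquad a=2\tau+2,\quad0<\de<s\le s_0 .
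\end{equation}

3. \emph{Iteration.} Differentiating the definition of $Z$ shows that the first column of $B\,Dg_\e(H)M$ is $(1,0)+BZ'$. The determinant of this matrix is $1$, so it equals $J+O(|Z'|)$. Solve (\ref{eq:7.2}) with $G=-BZ$, and replace $(h,\lambda)$ with $(h+M\xi,\lambda+\mu)$. The average of $h$ is unchanged. The new error is $O(|Z'||\xi|+|\xi|^2)$, so its norm on $S_{s-2\de}$ is at most $C\de^{-2a}\|Z\|_s^2$.

Start from $h=(0,c)$, $\lambda=0$ and $s=3w$, where $\|Z\|_{3w}=O(|c|+|\e-\e_*|)$. Use $\de_n=2^{-n-2}w$ at the $n$-th step, $n\ge0$. By Lemma \ref{lem:3.2}, if $\calN$ is small, then $h$ and $h'$ remain $O(|c|+|\e-\e_*|)$, and the iteration converges on $S_{2w}$ to a solution of (\ref{eq:7.1}). Every step is holomorphic in $(\e,c)$, and hence so is the limit $(H,\lambda)$.

Write the first component of $\Psi\circ H$ as $\theta+\tilde u(\theta)$, and set $U(\theta)=\tilde u(\theta-\av{\tilde u})-\av{\tilde u}$. If $\lambda(\e,c)=0$, this is a solution at $\e$. If $\lambda\equiv0$, then $\partial_cH$ solves $Dg_\e(H)\eta=\eta^+$. It is not a multiple of $H'$, because $\av{\partial_cH}=(0,1)$ and $\av{H'}=(1,0)$. By Lemma \ref{lem:7.1}(1) the torsion vanishes. This proves (1).

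4. \emph{Uniqueness.} Let $u$ be as in (2), and write $\Psi^{-1}\circ K=(\theta,0)+\tilde h$. Set $c(u)=\av{\tilde h_2}$ and $\de=w'/4$. After shifting $\theta$ by $-\av{\tilde h_1}$, we obtain a solution $\tilde H$ of (\ref{eq:7.1}) with counterterm $0$ and $c=c(u)$, close to $(\theta,0)$ on $S_{3\de}$. Let $(H,\lambda)$ be the solution of item 3 with the same $(\e,c)$, and set $v=\tilde H-H$. Subtracting the two equations shows that $(M^{-1}v,-\lambda)$ solves (\ref{eq:7.2}) with $G=O(|v|^2)$. By (\ref{eq:7.3}) and Hadamard's three lines theorem,
\[
\|v\|_\de+|\lambda|\le C\de^{-a}\|v\|_{2\de}^2\le C\de^{-a}\|v\|_{3\de}\|v\|_\de .
\]
As $\|v\|_{3\de}$ is small, $v=0$ and $\lambda=0$. Undoing the shift and using $\av u=0$ gives $u=U(\cdot,\e,c)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}

1. Suppose that (b) fails. There are $t_n\to1$ and $0<w\le1/5$ such that the solutions $u_n=u_{P_{t_n}}$ satisfy $\s(u_n)\ge10w$. Set $\e_n=\e(t_n)$. Since $\e_*\ne0$, Lemma \ref{lem:5.1} and Montel's theorem allow us to assume that $u_n$ converges, locally uniformly on $S_{5w}$, to a solution $u_*$ at $\e_*$.

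Apply Lemma \ref{lem:7.2} first at $u_n$, with $w'$ so small that the family $P_{t_n}$ is defined on $S_{2w'}$. By part (2), this family is in fact holomorphic on $S_w$ for $\e$ near $\e_n$. Now apply the lemma at $u_*$, with $w'=w/2$. For large $n$, and $\e$ near $\e_n$, the family $P_{t_n}$ has the form
\[
U(\theta,\e,c_n(\e)),\qquad\lambda(\e,c_n(\e))=0,
\]
where $c_n$ is holomorphic and $c_n(\e_n)\to0$.

By Lemmas \ref{lem:7.1}(3) and \ref{lem:7.2}(1), $\lambda$ is not identically zero. So, near $(\e_*,0)$, its zero set is a finite union of irreducible analytic curves. Apart from the line $\e=\e_*$, each of them has a Puiseux parametrisation $\e=\e_*+\zeta^\nu$, $c=c(\zeta)$, $|\zeta|<\zeta_0$. For large $n$ the graph of $c_n$ lies on one of these curves, and $0<|\e(t)-\e_*|<\zeta_0^\nu$ for all $t\in[t_n,1)$. By uniqueness of analytic continuation, for these $t$ the family $P_t$ is a determination of
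\begin{equation}\label{eq:7.4}
U(\theta,\e_*+\zeta^\nu,c(\zeta))=\sum_{j\ge0}U_j(\theta)\zeta^j .
\end{equation}
The path does not lift on $[0,1]$, so $U_j\not\equiv0$ for some $j$ which is not a multiple of $\nu$. This is case (a).

2. Every ray stops within the disc $|\e|\le R$, by Lemma \ref{lem:4.1}. Let $\e_*$ be a branch point, and let $P$ be a determination of (\ref{eq:7.4}) at a point close to $\e_*$. Then $\e_*$ is the only singularity of the family on the circle $|\e-p(P)|=r(P)$, so that $\e_*$ is determined by $P$. We can take $P$ in a fixed countable dense subset of $\Sigma$. Hence the branch points are countable, and (b) holds on all but countably many rays.

3. Suppose that (a) holds on a real ray. Let $j$ be the least index in (\ref{eq:7.4}) such that $U_j\not\equiv0$ and $\nu$ does not divide $j$. The terms of order $\zeta^j$ in (\ref{eq:2.1}) give $\Delta U_j=\e_*F'(\theta+U_0)U_j$ and $\av{U_j}=0$. So $(U_j,U_j^+)$ solves the equation of Lemma \ref{lem:7.1}(1) and is not a multiple of $K'$. Therefore $\calT(U_0)=0$.

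On the other hand, along the ray the solutions are real, and they vary continuously from $0$ to $U_0$. At the start $x'=1$. Suppose that, for some solution along the way, $x'\ge0$ and $x'(\theta_0)=0$. Differentiating (\ref{eq:2.1}) gives $x'(\theta_0+\om)+x'(\theta_0-\om)=0$, and hence $K'(\theta_0)=0$, which is impossible. So $x'>0$ up to and including $U_0$. Then $\calT(U_0)>0$ by Lemma \ref{lem:7.1}(2), a contradiction. \qed

\section{Multivaluedness near a resonance}\label{sec:8}

For small $\om$, and $\e=\om^2\kappa$, equation (\ref{eq:2.1}) with $F=\sin$ is close to the pendulum equation $x''=\kappa\sin x$. This limit was studied in \cite{BM,BG1}. We show that a multivaluedness of the limit survives.

The rotations of the pendulum are given by the Jacobi amplitude \cite[Ch.~22]{WW}. In terms of the nome $q$, with $|q|<1$, they are
\[
x_0(\theta,q)=\theta+4\sum_{k\ge1}\frac{q^k\sin k\theta}{k(1+q^{2k})},\qquad
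\kappa(q)=-4q\Bigl(\sum_{k\ge0}q^{k(k+1)}\Bigr)^4=-4(q+4q^3+\dots).
\]
The function $x_0$ is holomorphic for $|\im\theta|<\log(1/|q|)$. Its derivative is a multiple of the Jacobi function ${\rm dn}$, and has no zeros in that strip.

By the area theorem, a univalent function $q+a_3q^3+\dots$ on the unit disc has $|a_3|\le1$. So $\kappa(q_1)=\kappa(q_2)$ for some $q_1\ne q_2$. The holomorphic functions $\kappa'(q)$ and $\av{(x_0')^{-2}}$ do not vanish at $q=0$, so their zeros are isolated. Since $\kappa$ is an open map, we can assume that $q_1$ and $q_2$ are not among these zeros. Choose a connected open set $Q$ which contains $0,q_1,q_2$, and whose closure lies in the unit disc and avoids the zeros. Choose $0<w\le1/2$ with $3w<\log(1/|q|)$ on $Q$.

Let $\om=2\pi/(n+\phi)$, with $n\ge1$. Since $\dist(l\phi,\ZZZ)\ge1/(3|l|)$ for all integers $l\neq0$, one has
\begin{equation}\label{eq:8.1}
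|e^{ik\om}-1|\ge\frac{2\om}\pi\min_{l\in\ZZZ}|k-l(n+\phi)|\ge\frac\om{5|k|}\qquad\forall k\ne0 .
\end{equation}

\begin{lemma}\label{lem:8.1}
For $n$ large there is a holomorphic function $u(\theta,q)$ on $S_w\times Q$ such that $u(\cdot,q)$ is a solution at $\e=\om^2\kappa(q)$ and $\theta+u=x_0+O(\om^2)$.
\end{lemma}

\begin{proof}
We use the scheme of Levi and Moser \cite{LM}. Set $\partial^+v=(v^+-v)/\om$ and $\partial^-v=(v-v^-)/\om$. By (\ref{eq:8.1}) and Lemma \ref{lem:3.2}, these operators have inverses on functions with zero average, with bounds uniform in $n$. For $x$ close to $x_0$ set $Z(x)=\partial^+\partial^-x-\kappa\sin x$ and $\ell=x'$. Then $\av{\ell Z}=0$, and for periodic $z$
\[
\ell\;DZ(x)[\ell z]=\partial^-(\ell\ell^+\partial^+z)+\ell zZ' .
\]
We solve $\partial^-(\ell\ell^+\partial^+z)=-\ell Z$ in two steps. The first integration constant is chosen so that the expression for $\partial^+z$ has zero average. This is possible because $\av{1/(\ell\ell^+)}$ is close to $\av{(x_0')^{-2}}$, and hence bounded away from zero. The second constant is chosen so that $\av{\ell z}=0$.

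One has $\|z\|_{s-\de}\le C\de^{-4}\|Z\|_s$ and $Z(x+\ell z)=zZ'+O(|z|^2)$. So the new error on $S_{s-2\de}$ is at most $C\de^{-8}\|Z\|_s^2$, with $C$ independent of $n$ and of $q\in Q$. Initially $\|Z(x_0)\|_{2w}=O(\om^2)$. By Lemma \ref{lem:3.2} the iteration, with $\de_j=2^{-j-2}w$, converges on $S_w$, holomorphically in $q$. The total correction to $x$ and to $x'$ is $O(\om^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Since $\kappa'\neq0$ on $Q$, Lemma \ref{lem:8.1} associates with each $q\in Q$ a family at $\om^2\kappa(q)$. At $q=0$ this is the Lindstedt series, by uniqueness of the formal solution. As $Q$ is connected, all these families belong to $\Sigma$. Those associated with $q_1$ and $q_2$ have the same base point. For large $n$ the two solutions are different, because the coefficient $4q/(1+q^2)$ of $\sin\theta$ in $x_0$ is injective on the unit disc. Being analytic, they agree at only finitely many points of $\TTT$.
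\end{proof}

\appendix

\section{Higher dimension}\label{app:a}

The following lemma replaces Lemma \ref{lem:3.1}.

\begin{lemma}\label{lem:a.1}
If $V$ satisfies (V1) or (V2), there is $c>0$ such that every path in $\CCC^d$ which starts at a point $z$ and reaches distance $1$ from it contains a point $x$ with $|F(x)-F(z)|\ge c$.
\end{lemma}

\begin{proof}
In case (V1) one has $F=\sum_jk_jW_j'(k_j\cdot x)$. Along the path one of the variables $k_j\cdot x$ moves by a definite amount, so Lemma \ref{lem:3.1} applies to $W_j'$. The conclusion follows because the $k_j$ are independent. Now assume (V2).

1. Let $|\im z_n|\to\infty$. Set $a_n(k)=V_ke^{ik\cdot z_n}$ and $A_n=\max_k|a_n(k)|$. The origin is interior to the polygon, so $A_n\to\infty$. Along a subsequence, $V(z_n+x)/A_n$ converges to a non-zero function $V_\infty(x)$. The modes of $V_\infty$ lie on a face of the polygon, namely the one where $k\cdot\eta$ is minimal, $\eta$ being a limit of $\im z_n/|\im z_n|$.

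If there are at least two modes, the face is an edge $L$ and the component of $\im z_n$ along $L$ is bounded. Then $V_\infty$ is a multiple of a translate of $V_L$. Otherwise $V_\infty$ is a multiple of a single exponential $e^{ik_1\cdot x}$, with $k_1\neq0$. In both cases $\nabla V_\infty(0)\ne0$, so that $|F(z_n)|\to\infty$. It follows that the fibres of $F$ are compact analytic subsets of $(\CCC/2\pi\ZZZ)^2$, and hence are finite.

2. Suppose that the lemma fails. There are paths $\Gamma_n$, joining $z_n$ to the boundary of the unit ball centred at $z_n$ within that ball, on which the oscillation of $F$ tends to zero. We can assume that $\Gamma_n-z_n$ converges in the Hausdorff metric to a connected set $\Gamma\ni0$, which is not a point. If $\im z_n$ is bounded, a translate of $\Gamma$ lies in a fibre of $F$, which is impossible. So we can assume that we are in the situation of item 1, and then $\nabla V_\infty$ is constant on $\Gamma$.

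In the case of an edge, choose linear coordinates $(t,s)$ in which $V_\infty=e^{it}W(s)$, where $W$ is a sum of at least two exponentials. On $\Gamma$ one has $e^{it}(W(s),W'(s))=(\alpha,\beta)$, and $(\alpha,\beta)\ne0$ by (V2). The non-trivial equation $\alpha W'=\beta W$ confines $s$ to a discrete set, and then $t$ is confined to a discrete set too. This is a contradiction.

In the case of a single mode, $\Gamma$ lies on the line $\CCC\xi$, where $\xi\in\RRR^2\setminus\{0\}$ is orthogonal to $k_1$. Consider $\xi\cdot F(z_n+x)=i\sum_k(k\cdot\xi)a_n(k)e^{ik\cdot x}$, and divide it by $A_n'=\max\{|a_n(k)|:k\cdot\xi\ne0\}$. The numbers $A_n'$ are bounded away from zero, since $|a_n(k)a_n(-k)|=|V_k|^2$. So a subsequence of the quotients converges to a non-zero sum of exponentials which is constant on $\Gamma$. Its modes have non-zero values of $k\cdot\xi$. These values are distinct, because two modes with the same value differ by a multiple of $k_1$, and $|k_1\cdot\im z_n|\to\infty$. So the limit is not constant on $\CCC\xi$, and its level sets on this line are discrete. This is again a contradiction.
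\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:5}]
Repeat the proof of Lemma \ref{lem:4.1} with $1$ in place of $\pi$, on a shortest segment of $\RRR^d$ whose end points satisfy $|x(\theta)-x(\theta')|\ge1$. By Lemma \ref{lem:a.1}, solutions exist only for $|\e|\le R:=4/c$.

Define $\Sigma$ and $r(P)$ as before, and define $r(\theta,P)$, $v$ and $v^*$ by means of the Taylor coefficients of the pair $K=(x,x^+)$. Hartogs' lemma holds for plurisubharmonic functions. Moreover $v=v^*$ outside a pluripolar set \cite{BT}, and a pluripolar set meets $\RRR^d$ in a set of Lebesgue measure zero \cite{K}.

If $v^*(\theta_*)<-\log r(P)$ at some $\theta_*\in\TTT^d$, then $K$ is holomorphic on $D\times\{|\e-p(P)|<r_1\}$, for a small complex ball $D$ centred at $\theta_*$ and some $r_1>r(P)$. Since $K(\theta+n\om,\e)=f_\e^n(K(\theta,\e))$, and $f_\e$ is entire in all its variables, the same holds on each ball $D+n\om$. The extensions agree for $\e$ near $p(P)$, and hence for all $\e$ in the disc. Finitely many of the balls cover $\TTT^d$, which contradicts the definition of $r(P)$. So $r(\theta,P)=r(P)$ for almost every $\theta$, and we conclude as in the proof of Theorem \ref{thm:1}.
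\end{proof}

\section{Elliptic fixed points}\label{app:b}

The discrete analogue of the problem of \cite{CGP}, in one degree of freedom, is
\[
x^++x^--2x\cos\om+\eta x+\e^{-1}g(\e x)=0 .
\]
Here $g(X)=g_2X^2+\dots+g_mX^m$, with $m\geq2$ and $g_m\ne0$. The unknowns are the counterterm $\eta(\e)$ and a periodic function $x(\theta,\e)=2\cos\theta+O(\e)$, whose Fourier coefficients of order $\pm1$ are fixed to be $1$.

Put $X=\e x$, and suppose that $X(\TTT)$ has diameter at least $h>0$. Take a shortest interval on which $X$ moves by $h$. On it $X^++X^-$ differs from its initial value by at most $2h$. By factorisation and Chebyshev's inequality, as in Lemma \ref{lem:3.1}, the polynomial $g(X)+(\eta-2\cos\om)X$ differs from its initial value by at least $2|g_m|(h/4)^m$ somewhere on the interval, whatever $\eta$ is. Therefore
\[
h\le R:=(4^m/|g_m|)^{1/(m-1)}.
\]
The first Fourier coefficient of $X$ is $\e$, so $|\e|\le R$ for every continuous solution.

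The recurrence is polynomial in $x$, $\eta$ and $\e$, so the proof of Theorem \ref{thm:5} applies to the triple $(x,x^+,\eta)$. Hence, whenever the expansion in $\e$ converges, for almost every $\theta$ this triple cannot be continued along any path which leaves the disc $|\e|\le R$.

\end{document}
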